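\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mc}{{\mathcal M}^{\rm c}}
\newcommand{\Eff}{\overline{\rm Eff}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FS}{\omega_{\rm FS}}
\newcommand{\head}[1]{\vspace{2ex}\begin{center}{\bf #1}\end{center}}

\begin{document}

\begin{center}
{\large {\bf Theta classes, and the non-polyhedrality}}
\vspace{1ex}

{\large {\bf of the pseudoeffective cone of the universal curve}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{Abstract}

For every $g \geq 3$, we prove that the pseudoeffective cone of divisors on
the moduli space $\Mb_{g,1}$ of stable $1$-pointed curves is not polyhedral.
Together with earlier results, this determines all pairs $g, n \geq 1$ for
which the pseudoeffective cone of $\Mb_{g,n}$ is polyhedral. The proof
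examines the cone near the class given by the N\'eron--Tate height of
$K_C - (2g-2)P$.

\head{1. Introduction}

Let $\Mb_{g,n}$ be the moduli stack over $\CC$ of stable $n$-pointed curves of
genus $g$, and let
$$
\Eff \left( \Mb_{g,n} \right) \subset {\rm Pic} \left( \Mb_{g,n} \right) \otimes \RR
$$
be its {\it pseudoeffective cone}, the closure of the cone spanned by effective
divisors. A basic problem in the birational geometry of $\Mb_{g,n}$ is to
decide when this cone is {\it polyhedral}, i.e., spanned by finitely many rays.

The cone is polyhedral for $(g,n) = (1,1), (1,2)$, where the Picard number is
at most $2$, and for $(g,n) = (2,1)$ by Rulla [R]. It is not polyhedral for
$g = 1$, $n \geq 3$ by Chen--Coskun [CC], nor for $g = 0$, $n \geq 10$ by
Castravet--Laface--Tevelev--Ugaglia [CLTU]. For $g \geq 2$, Mullane proved
non-polyhedrality first when $n \geq g+1$ [M1], and then for all $n \geq 2$
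[M2]. His arguments use the geometry of a power $C^n$, $n \geq 2$, of a fixed
curve, and they leave open the case of the universal curve $\Mb_{g,1}$. For
$g \geq 3$, Keel [K] found a nef line bundle on $\Mb_{g,1}$ which is not
semiample, but this does not determine the shape of the cone. The main result
of this paper is:
\vspace{2ex}

{\bf Theorem} (cf. Theorem 6.2).
{\it If $g \geq 3$, then $\Eff \left( \Mb_{g,1} \right)$ is not polyhedral.}
\vspace{2ex}

Consequently, for $g, n \geq 1$ the cone $\Eff(\Mb_{g,n})$ is polyhedral
exactly when $(g,n)$ is $(1,1)$, $(1,2)$ or $(2,1)$. We obtain no result for
$n = 0$.

The proof takes place on the locus $\Mc_{g,1}$ of curves of compact type. Let
$\theta$ be the pullback of the symmetric theta class of the universal Jacobian
by the section $K_C - (2g-2)P$. Let $\Delta_1$, with class $\delta_1$, be the
divisor of curves having an unmarked elliptic tail. We denote by $\lambda_g$
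the top Chern class of the Hodge bundle, and by $\kappa$ the ample class
$\kappa_1$. Our first step gives a supporting hyperplane of the cone:
\vspace{2ex}

{\bf Theorem} (cf. Theorem 4.4).
{\it The curve class $\lambda_g \, \theta^g \kappa^{g-3}$ has degree $0$ on
$\theta$ and on $\Delta_1$. It has positive degree on every other prime divisor
of $\Mc_{g,1}$.}
\vspace{2ex}

From this we deduce that no class $a \theta - \delta_1$ is a limit of effective
classes. On the other hand, we construct effective divisors in classes
$a \theta + L_0 - t \delta_1$, where $L_0$ is fixed and $t$ is arbitrarily
large. Thus the direction $-\delta_1$ is tangent to the cone at $\theta$ but
does not point into it, which is impossible for a polyhedral cone. The divisor
$\Delta_1$ is special because the section $K_C - (2g-2)P$ has no component on
an elliptic tail.

Several ingredients come from earlier work. Integration against $\lambda_g$ on
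curves of compact type is standard in the theory of tautological rings (cf.
[FP]), and the classes $\theta$ and $\theta^g$ were studied by Hain [H].
Pandharipande [P] used nef tautological classes in place of moving curves to
bound effective divisors. The comparison of multiplication by large integers
with the Betti form is a method of Habegger, Gao and Dimitrov (cf. [DGH]). For
strict positivity we use a theorem of Andr\'e--Corvaja--Zannier and Gao [ACZ]
on the rank of the Betti map.

\head{2. Theta classes on curves of compact type}

2.1. \
We work over $\CC$, and Chow groups have rational or real coefficients. General
facts on moduli of curves may be found in [ACG]. Let $h, n \geq 1$, and let
$\Mc_{h,n} = \Mb_{h,n} - \Delta_0$ be the locus of curves of compact type. The
class $\kappa = \kappa_1$, defined by the logarithmic dualizing sheaf, is ample
on $\Mb_{h,n}$. Under a clutching map it pulls back to the sum of the classes
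$\kappa$ of the factors. Each cotangent line class $\psi_i$ is nef and big
[K, Section 4].

The pullback of the Hodge bundle ${\mathbb E}$ to $\Mb_{h-1,n+2}$ has a trivial
quotient. Hence $\lambda_h = c_h({\mathbb E})$ annihilates all cycles supported
on $\Delta_0$. For a cycle $Z$ of dimension $h+k$ and divisor classes
$L_1,\dots,L_k$ on $\Mc_{h,n}$, we may therefore define
$$
\langle L_1 \cdots L_k \rangle_Z =
\deg \left( \lambda_h \overline{L}_1 \cdots \overline{L}_k \cap
[\overline{Z}] \right),
$$
using arbitrary extensions to $\Mb_{h,n}$. This number depends only on the
class of $L_1 \cdots L_k \cap [Z]$ in the Chow group of $\Mc_{h,n}$. When
$Z = \Mc_{h,n}$, we write it as $\langle L_1 \cdots L_k \rangle_{h,n}$.
\vspace{2ex}

2.2. \
Let $\pi : {\mathcal J} \to \Mc_{h,n}$ be the universal Jacobian. Let
${\mathcal L}$ be the symmetric line bundle on ${\mathcal J}$, trivialized
along the zero section, obtained by pulling back the Poincar\'e bundle along
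the graph of the principal polarization. It induces twice this polarization.
For $x = (x_1,\dots,x_n) \in {\mathbb Z}^n$ with $\sum x_i = 2h-2$, the class
$K_C - \sum x_i P_i$ extends to a section $s_x$ of ${\mathcal J}$, by twisting
to multidegree $0$. Put
$$
\theta_x = \tfrac{1}{2} c_1 \left( s_x^* {\mathcal L} \right).
$$
By [DM], the $(k+1)$st power of a symmetric rigidified divisor class vanishes
on an abelian scheme of relative dimension $k$ over a smooth quasi-projective
base. Applying this after a proper generically finite base change, we have
$$
\langle \theta_x^{h+1} L_1 \cdots L_k \rangle_Z = 0. \eqno(2.1)
$$
Let $\Delta_1 \subset \Mc_{h,n}$ be the image of the clutching map from
$\Mc_{1,1} \times \Mc_{h-1,n+1}$. On this product, $s_x$ has component $0$ in
the Jacobian of the elliptic tail. So it lies in an abelian subscheme of
relative dimension $h-1$, and
$$
\langle \theta_x^{h} L_1 \cdots L_k \rangle_{\Delta_1} = 0. \eqno(2.2)
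$$

2.3. \
Fix $g \geq 3$, and put $\theta = \theta_{(2g-2)}$ on $\Mc_{g,1}$. For
$1 \leq h \leq g-1$, let $\Delta_h$, with class $\delta_h$, be the image of
$$
\xi_h : \Mc_{h,1} \times \Mc_{g-h,2} \to \Mc_{g,1},
$$
which glues the point of the first curve to the second point of the second
curve. Thus $h$ is the genus of the {\it unmarked} side. The Jacobian splits
over this product, and twisting to multidegree $0$ gives
$$
\xi_h^* \lambda_g = \lambda_h \times \lambda_{g-h}, \qquad
\xi_h^* \theta = {\rm pr}_1^* \theta_{(2h-2)} +
{\rm pr}_2^* \theta_{(2g-2,-2h)}. \eqno(2.3)
$$
On $V = {\rm Pic}(\Mc_{g,1}) \otimes \RR$ we define the symmetric bilinear form
$$
Q(L, L') = \langle \theta^{g-1} \kappa^{g-3} L L' \rangle_{g,1}.
$$

{\it Remark.}
By [H], $\theta = 2g(g-1) \psi_1 - 6 \lambda_1 - \sum_h 2h(h-1) \delta_h$.
The proofs do not use this formula.
\vspace{2ex}

2.4. \
We recall three theorems. The {\it Betti map} of a section of an abelian scheme
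is the locally defined map given by its real coordinates with respect to a
basis of periods. A local holomorphic section with constant Betti map is called
{\it horizontal}.
\vspace{2ex}

{\bf Theorem A} (cf. [CKS, Section 5], [Ko, Section 5]).
{\it Take a family of stable curves over a smooth projective variety
$\overline{Y}$, of compact type over the complement $Y$ of a normal crossing
divisor. Then the Chern numbers of its Hodge bundle are the integrals over $Y$
of the corresponding Chern forms of the Hodge metric.}
\vspace{2ex}

{\bf Theorem B} (Andr\'e--Corvaja--Zannier, with Gao [ACZ]).
{\it Let ${\mathcal A} \to S$ be a principally polarized abelian scheme of
relative dimension $g$ over a smooth complex variety. Assume that it has no
non-trivial endomorphism on any finite covering of $S$, and that the image of
$S$ in ${\mathcal A}_g$ has dimension $\geq g$. Then the Betti map of any
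non-torsion section is generically a submersion.}
\vspace{2ex}

{\bf Theorem C} (Ciliberto--van der Geer--Teixidor i Bigas [CGT]).
{\it The Jacobian of a very general member of an irreducible subvariety of
${\mathcal M}_g$ of dimension $> 2g-2$ has endomorphism ring ${\mathbb Z}$.}

\head{3. A positivity criterion}

3.1. \
Let $Z \subset \Mc_{h,n}$ be an integral closed substack, and put $s = s_x$.
Choose a smooth projective variety $X$ with a generically finite surjection to
$\overline{Z}$, and let $U \subset X$ be the inverse image of $Z$. We keep the
same notation for objects pulled back to $U$. Choose an ample divisor $H$ on
$X$ such that $\pi_*({\mathcal L}^{2})(H)$ is generated on $U$ by finitely many
sections. These give a closed immersion ${\mathcal J} \subset \PP^r \times U$.
For $N \geq 1$, the section $Ns$ then gives a morphism
$$
\phi_N : U \to \PP^r, \qquad
c_1 \left( \phi_N^* {\mathcal O}(1) \right) = 4 N^2 \theta_x + H. \eqno(3.1)
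$$

The bundle ${\mathcal L}$ has a hermitian metric whose Chern form is $2b$,
where $b$ is the {\it Betti form} (cf. [Mo], [DGH, Section 2]). The form $b$ is
positive on the fibers, its kernel consists of the directions tangent to
horizontal sections, and $[N]^* b = N^2 b$. Put $\beta = s^* b$, and denote
Fubini--Study forms by $\FS$.
\vspace{2ex}

{\bf Lemma 3.1.}
{\it For each $j$, the forms $\left( \phi_N^* \FS / 4N^2 \right)^j$ converge
weakly to $\beta^j$ on $U$ as $N \to \infty$.}
\vspace{2ex}

{\it Proof.}
Over a small ball in $U$, we have $\FS|_{\mathcal J} = 4b + dd^c \varrho$ with
$\varrho$ smooth and bounded. Hence
$$
\phi_N^* \FS / 4N^2 = \beta + dd^c \left( \varrho \circ (Ns) / 4N^2 \right).
$$
These forms are semipositive and have uniformly convergent potentials, so their
powers converge weakly [BT].
\ $\square$
\vspace{2ex}

3.2. \
Let $p = (C; P_1,\dots,P_n)$ be a point with $C$ smooth, and put $K = K_C$. The
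cotangent space of the moduli stack at $p$ is $H^0(2K + \sum P_i)$. There is a
unitary flat line bundle $F$ on $C$ and a meromorphic $F$-valued $1$-form
$\sigma$ with divisor $\sum x_i P_i$. We define
$$
\nabla : H^0(K) \to H^0 \left( 2K + \textstyle\sum P_i \right), \qquad
\nabla \omega = \sigma \cdot d(\omega / \sigma).
$$
Its kernel has dimension $\leq 1$, and is $0$ unless $F$ is trivial, i.e.,
unless $s(p) = 0$. In a coordinate $z$ centered at $P_i$,
$$
\omega = (z^j + \cdots) \, dz \quad \Longrightarrow \quad
\nabla \omega = \left( (j - x_i) z^{j-1} + \cdots \right) dz^2. \eqno(3.2)
$$
Fix an orthonormal basis $\omega_1,\dots,\omega_h$ of $H^0(K)$. For a cotangent
vector $\eta$, put $|\eta|^2 = \sqrt{-1} \, \eta \wedge \overline{\eta}$. Let
$\gamma$ be the top Chern form of ${\mathbb E}$ for the Hodge metric.
\vspace{2ex}

{\bf Lemma 3.2.}
{\it At $p$, up to positive constant factors,
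$$
\beta = \sum_{i=1}^h |\nabla \omega_i|^2, \qquad
\gamma = \int_{H^0(K)} \bigwedge_{i=1}^h |\omega \omega_i|^2 \, d\mu(\omega),
$$
where $\mu$ is the standard Gaussian measure.}
\vspace{2ex}

{\it Proof.}
Let $s_0$ be the horizontal section through $s(p)$; it is given by $F^{-1}$
with constant holonomy. At $p$, the form $\beta$ is the pullback of the
polarization by the differential of $s - s_0$, which takes values in
$H^1({\mathcal O}_C)$. The tangent space at $p$ is spanned by deformations
which reglue a small disc, disjoint from the $P_i$, by $1 + \varepsilon v$ for
a vector field $v$ on the punctured disc. The form $\sigma$ trivializes
$K \otimes F(-\sum x_i P_i)$ on both pieces. Hence the differential of
$s - s_0$ sends $v$ to the class of $\pm d(v\sigma)/\sigma$. Since
$$
{\rm Res} \left( \omega \cdot d(v \sigma)/\sigma \right)
= - {\rm Res} \left( v \cdot \nabla \omega \right),
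$$
its transpose is $\pm \nabla$. This proves the first formula.

By [G], the curvature matrix of ${\mathbb E}$ is a positive multiple of
$\left( \sum_k A_{ik} \wedge \overline{A_{jk}} \right)_{i,j}$, where
$A_{ik} = \omega_i \omega_k$. Write $\omega = \sum v_k \omega_k$ and use Wick's
formula
$$
\int \prod_i v_{k_i} \overline{v_{l_i}} \, d\mu
= \sum_{\tau \in {\mathfrak S}_h} \prod_i \delta_{k_i, l_{\tau(i)}}.
$$
Permuting the barred $1$-forms by $\tau$ produces the sign of $\tau$. So the
integral in the statement equals
$\det \left( \sqrt{-1} \sum_k A_{ik} \wedge \overline{A_{jk}} \right)$.
\ $\square$
\vspace{2ex}

3.3. \
We now obtain the criterion.
\vspace{2ex}

{\bf Proposition 3.3.}
{\it Let $Z \subset \Mc_{h,n}$ be integral and closed, of dimension $h+j+e$
with $j, e \geq 0$.

{\rm (1)} We have $\langle \theta_x^j \kappa^e \rangle_Z \geq 0$.

{\rm (2)} Let $j = h$. Assume that there are a smooth point $p$ of $Z$ with $C$
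smooth, and $\omega \in H^0(K)$, such that the image of
$\nabla H^0(K) + \omega H^0(K)$ in $T_p^* Z$ has dimension $2h$. Then
$\langle \theta_x^h \kappa^e \rangle_Z > 0$.}
\vspace{2ex}

{\it Proof.}
A multiple $m\kappa$ defines a generically finite morphism $\iota$ from $X$ to
a projective space. Put $\alpha = \iota^* \FS$. Let $Y \subset U$ be the
intersection of the pullbacks of $j$ general hyperplanes by $\phi_N$ and $e$
general hyperplanes by $\iota$. It is smooth of dimension $h$, or empty. By
(3.1) and Theorem A, applied to a compactification of $Y$ over $X$,
$$
\deg(U/Z) \cdot \left( m^e (4N^2)^j \langle \theta_x^j \kappa^e \rangle_Z
+ O(N^{2j-2}) \right) = \int_Y \gamma .
$$
The left side does not depend on the hyperplanes. The form $\gamma$ is strongly
positive on $U$, by Lemma 3.2 and continuity. Averaging over the hyperplanes by
Crofton's formula, we see that the left side equals
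$$
\int_U \gamma \wedge (\phi_N^* \FS)^j \wedge \alpha^e .
$$
The integrand is nonnegative. Let $\chi$ be a smooth function on $U$ with
compact support and $0 \leq \chi \leq 1$. Dividing by $(4N^2)^j$ and using
Lemma 3.1, we get
$$
\deg(U/Z) \cdot m^e \langle \theta_x^j \kappa^e \rangle_Z \geq
\int_U \chi \, \gamma \wedge \beta^j \wedge \alpha^e \geq 0 .
$$
Under the assumption of (2), Lemma 3.2 shows that the strongly positive form
$\gamma \wedge \beta^h$ on $Z$ is nonzero near $p$. On a dense open subset of
$U$, the map to $Z$ is \'etale and $\alpha$ is positive definite. Hence the
last integral is positive for a suitable $\chi$.
\ $\square$

\head{4. A supporting hyperplane}

4.1. \
To apply the criterion, we study products of holomorphic $1$-forms.
\vspace{2ex}

{\bf Lemma 4.1.}
{\it Let $C$ be a smooth curve of genus $h \geq 1$. Let $W \subset H^0(2K)$ be
a subspace such that $W \cap \omega H^0(K) \neq 0$ for all nonzero
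$\omega \in H^0(K)$.

{\rm (1)} We have $\dim W \geq h$.

{\rm (2)} If $\dim W = h$, then every element of $W$ is a product of two
holomorphic $1$-forms.

{\rm (3)} If moreover $h \geq 3$, and $C$ is non-hyperelliptic with simple
Jacobian, then $W = \omega_0 H^0(K)$ for some $\omega_0 \in H^0(K)$.}
\vspace{2ex}

{\it Proof.}
The addition map $|K| \times |K| \to |2K|$ is finite. The inverse image of the
linear system $|W|$ surjects onto the first factor, hence so does one of its
irreducible components $Y$. Then $h - 1 \leq \dim Y \leq \dim W - 1$, which
gives (1). If $\dim W = h$, then $Y \to |W|$ is surjective, which gives (2).

For (3), let $f : C \to C' \subset \PP^{h-1}$ be the morphism defined by the
moving part of $|W|$. Any two distinct points impose independent conditions on
$|K|$. Hence a general canonical divisor is reduced, avoids the base points of
$|W|$, and contains no two points of one fiber of $f$. It is contained in a
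member of $|W|$, so $\deg C' \geq 2h-2$ and therefore $\deg f \leq 2$. Degree
$2$ is impossible, because $C$ is non-hyperelliptic and its Jacobian is simple.
Thus $f$ is birational.

Since $Y$ dominates both $|K|$ and $|W|$, a general hyperplane section of $C'$
contains a canonical divisor of $C$. The monodromy group of a general
hyperplane section is the full symmetric group [ACGH, Chapter III, \S 1]. So
any $2h-2$ of its points form a canonical divisor. If $\deg C' > 2h-2$, then
two distinct points of $C$ would be linearly equivalent. Therefore the moving
part of $|W|$ is $|K|$, and its fixed part is a canonical divisor.
\ $\square$
\vspace{2ex}

{\bf Proposition 4.2.}
{\it If $x_1 \neq 0$, then
$\langle \theta_x^h \kappa^{h-3+n} \rangle_{h,n} > 0$.}
\vspace{2ex}

{\it Proof.}
The section $s_x$ is not constant as $P_1$ moves on a fixed curve. Hence
$\nabla$ is injective at a general point. By (3.2), $\nabla \omega$ has a pole
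at $P_1$ whenever $\omega(P_1) \neq 0$. Thus $\nabla H^0(K) \cap H^0(2K)$ has
dimension $< h$. By Lemma 4.1 (1), there is $\omega \neq 0$ with
$\nabla H^0(K) \cap \omega H^0(K) = 0$, and Proposition 3.3 (2) applies.
\ $\square$
\vspace{2ex}

4.2. \
We return to $(h,n) = (g,1)$ and $x = (2g-2)$.
\vspace{2ex}

{\bf Lemma 4.3.}
{\it Let $C$ be non-hyperelliptic, and assume that
$\nabla H^0(K-P) \subset \omega_0 H^0(K)$ for some nonzero
$\omega_0 \in H^0(K)$. Then $g = 3$, and $(C;P)$ lies in a fixed closed
substack of ${\mathcal M}_{3,1}$ of codimension $\geq 2$.}
\vspace{2ex}

{\it Proof.}
There is $\omega \in H^0(K)$ with a simple zero at $P$. By (3.2),
$\nabla \omega$ does not vanish at $P$, and hence $\omega_0(P) \neq 0$. Let
$P'$ be a zero of $\omega_0$ of order $\nu$. For every $\omega \in H^0(K-P)$,
the form $d(\omega/\sigma)$ vanishes to order $\geq \nu$ at $P'$. Hence
$$
H^0(K - P - P') = H^0(K - P - (\nu+1)P'). \eqno(4.1)
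$$
This space has dimension $g-2$, so $h^0(P + (\nu+1)P') = \nu+1$ by
Riemann--Roch.

If $g \geq 4$, Clifford's theorem gives $\nu = 1$. The $2g-2$ zeros of
$\omega_0$ then give $2g-2$ distinct pencils $|P + 2P'|$. This is impossible,
since a non-hyperelliptic curve of genus $\geq 4$ has at most two pencils of
degree $3$.

If $g = 3$, write $C$ as a plane quartic with $P = (0:0:1)$, in such a way that
the line $z_2 = 0$ cuts out the divisor of $\omega_0$. Its equation is
$$
G = z_2^3 f_1 + z_2^2 f_2 + z_2 f_3 + f_4,
$$
where $f_i$ is a form of degree $i$ in $z_0, z_1$. By (4.1), the divisor of
$\omega_0$ is contained in the ramification divisor of the projection from $P$.
Away from $P$ the latter is cut out by $\partial G / \partial z_2$. So $f_4$
divides $f_3$, that is, $f_3 = 0$. Such equations depend on $10$ parameters,
and $GL_2 \times {\mathbb G}_m$ acts on the smooth ones with finite
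stabilizers. They give a locus of dimension $\leq 5$, whereas
$\dim {\mathcal M}_{3,1} = 7$.
\ $\square$
\vspace{2ex}

{\bf Theorem 4.4.}
{\it We have $Q(\theta, \theta) = Q(\theta, \delta_1) = 0$, and
$Q(\theta, D) > 0$ for every prime divisor $D \neq \Delta_1$ of $\Mc_{g,1}$.}
\vspace{2ex}

{\it Proof.}
The equalities are (2.1) and (2.2). If $2 \leq h \leq g-1$, then by (2.1) and
(2.3), $Q(\theta, \delta_h)$ is a positive multiple of
$$
\langle \theta_{(2h-2)}^h \kappa^{h-2} \rangle_{h,1} \cdot
\langle \theta_{(2g-2,-2h)}^{g-h} \kappa^{g-h-1} \rangle_{g-h,2},
$$
which is positive by Proposition 4.2.

Now let $D$ meet ${\mathcal M}_{g,1}$. Its image in ${\mathcal M}_g$ has
dimension $\geq 3g-4 > 2g-2$. By Theorem C, its very general Jacobian has
endomorphism ring ${\mathbb Z}$. The section $s$ is not torsion on $D$.
Otherwise $\beta|_D = 0$, so that $\nabla H^0(K)$ would lie in the conormal
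line of $D$, although it has dimension $\geq g-1 \geq 2$. By Theorem B, the
Betti map of $s$ is a submersion on a nonempty open subset of $D$. Take a very
general point $p = (C;P)$ of this subset, and let $\eta$ span the conormal line
of $D$ at $p$. By Lemma 3.2,
$$
W' = \nabla H^0(K) + \CC \eta
$$
has dimension $g+1$. By (3.2), it is not contained in the hyperplane $H^0(2K)$
of $H^0(2K+P)$. So $W = W' \cap H^0(2K)$ has dimension $g$, and it contains
$\nabla H^0(K-P)$.

We claim that $W \cap \omega H^0(K) = 0$ for some $\omega \neq 0$. If $C$ is
non-hyperelliptic, this follows from Lemma 4.1 (3) and Lemma 4.3. If $C$ is
hyperelliptic, then $g = 3$ and $D$ is the hyperelliptic divisor. In that case
$\eta$ is the holomorphic quadratic differential which is anti-invariant under
the hyperelliptic involution. It belongs to $W$ and is not a product of two
holomorphic $1$-forms, so the claim follows from Lemma 4.1 (2).

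For such an $\omega$, the sum $\nabla H^0(K) + \omega H^0(K) + \CC \eta$ has
dimension $2g+1$. Proposition 3.3 (2) gives $Q(\theta, D) > 0$.
\ $\square$
\vspace{2ex}

4.3. \
We need two more values of $Q$.
\vspace{2ex}

{\bf Proposition 4.5.}
{\it We have $Q(\delta_1, \kappa) > 0$ and $Q(\delta_1, \delta_1) < 0$.}
\vspace{2ex}

{\it Proof.}
Put $x = (2g-2,-2)$. The class $\lambda_1$ has degree $1/24$ on $\Mb_{1,1}$. So
(2.3) and Proposition 4.2 give
$$
Q(\delta_1, \kappa) =
\tfrac{1}{24} \langle \theta_x^{g-1} \kappa^{g-2} \rangle_{g-1,2} > 0 .
$$
The self-intersection formula reads
$\xi_1^* \delta_1 = - {\rm pr}_1^* \psi_1 + {\rm pr}_2^* (\delta_1 - \psi_2)$,
where the last $\delta_1$ is the class of unmarked elliptic tails in
$\Mc_{g-1,2}$. The first term contributes $0$ for reasons of dimension, and
this $\delta_1$ contributes $0$ by (2.2). Hence
$$
Q(\delta_1, \delta_1) =
- \tfrac{1}{24} \langle \theta_x^{g-1} \kappa^{g-3} \psi_2 \rangle_{g-1,2}.
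$$
Since $\psi_2$ is big, it is the sum of $\varepsilon \kappa$ and an effective
class for some $\varepsilon > 0$. The last bracket is therefore positive by
Propositions 3.3 (1) and 4.2.
\ $\square$

\head{5. Divisors of high multiplicity along elliptic tails}

5.1. \
In this section we prove:
\vspace{2ex}

{\bf Theorem 5.1.}
{\it There is $L_0 \in V$ such that for every positive integer $t$, the class
$a \theta + L_0 - t \delta_1$ is effective on $\Mc_{g,1}$ for some $a > 0$.}
\vspace{2ex}

Use the notation of 3.1 for $Z = \Mc_{g,1}$, and put $d = \dim X = 3g-2$. Let
$S \subset U$ be a prime divisor dominating $\Delta_1$. Choose an affine open
subset ${\rm Spec} \, R \subset U$ meeting $S$, so small that:
\begin{itemize}
\item $S$ is defined by some $u \in R$, and there is a derivation $\partial$ of
$R$ with $\partial u = 1$;
\item ${\mathcal O}(H)$ is trivial, and $s$ has homogeneous coordinates
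$w^{(0)} \in R^{r+1}$, one of which is $1$.
\end{itemize}
Choose generators $y_1,\dots,y_l$ of the $\CC$-algebra $R$. The {\it degree} of
$f \in R$ is the least degree of a polynomial in the $y_i$ representing $f$.
We denote by $\overline{f}$ the image of $f$ in the function field $\CC(S)$.

Over $R$ we have $[2]^* {\mathcal O}(1) \cong {\mathcal O}(4)$ on
${\mathcal J}$, and ${\mathcal L}^2$ is normally generated on the fibers [Koi].
Hence $[2]$ is given by quartic forms $F_0,\dots,F_r \in R[T_0,\dots,T_r]$
without common zero on ${\mathcal J}$. By the Nullstellensatz, there are
$e \geq 4$ and forms $G_{ij}$ of degree $e-4$ over $R$ such that
$$
T_i^e = \sum_j G_{ij} F_j \quad \mbox{on } {\mathcal J}. \eqno(5.1)
$$
Fix an integer $c \geq 1$ bounding the degrees of the $\partial y_i$, of the
entries of $w^{(0)}$, and of the coefficients of the $F_j$ and $G_{ij}$. Define
$w^{(k+1)} = F(w^{(k)}) \in R^{r+1}$. The entries of $w^{(k)}$ generate the
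unit ideal and are homogeneous coordinates of $2^k s$. By induction, they have
degree $\leq 2c \cdot 4^k$.

Let $Y_k$ and $S_k$ be the closures of the images of ${\rm Spec} \, R$ and of
$S \cap {\rm Spec} \, R$ under the immersion
$$
\left( w^{(k)}, (1 : y_1 : \cdots : y_l) \right) :
{\rm Spec} \, R \to \PP^r \times \PP^l .
$$
Their degrees are taken with respect to ${\mathcal O}(1,1)$.
\vspace{2ex}

{\bf Lemma 5.2.}
{\it There are $C_1, C_2 > 0$ such that for all large $k$,}
$$
\deg Y_k \geq C_1 4^{kg}, \qquad \deg S_k \leq C_2 4^{k(g-1)}.
$$

{\it Proof.}
By Lemma 3.2, $\beta$ has rank $g$ on some ball in ${\rm Spec} \, R$. The
degree of $Y_k$ is at least the integral of
$(\phi_{2^k}^* \FS)^g \wedge (y^* \FS)^{d-g}$ over this ball. So the first
inequality follows from Lemma 3.1.

Over the generic point of $S$, the section $s$ lies in the Jacobian $J'$ of the
component of genus $g-1$, and so does $2^k s$. The closure $\overline{J'}$ of
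$J'$ in $\PP^r \times \PP^l$ has dimension $(d-1) + (g-1)$ and does not depend
on $k$. The equations
$$
T_i \, \overline{w}^{(k)}_j - T_j \, \overline{w}^{(k)}_i = 0
$$
generate the maximal ideal of the point $2^k s$ of $J'$. Thus $g-1$ of them
form a system of local parameters there. Hence $S_k$ is an irreducible
component of the intersection of $\overline{J'}$ with $g-1$ hypersurfaces of
bidegree $(1, 2c \cdot 4^k)$. The refined B\'ezout theorem [F, Chapter 12]
gives the second inequality.
\ $\square$
\vspace{2ex}

5.2. \
Next we bound the poles of Taylor coefficients along $S$. The map
$$
{\mathcal T} : R \to \CC(S)[[z]], \qquad
{\mathcal T} f = \sum_{j \geq 0} f_j z^j, \quad
f_j = \overline{\partial^j f} / j!,
$$
is a ring homomorphism with ${\mathcal T} u = z$. Hence
${\rm ord}_z {\mathcal T} f = {\rm ord}_S f$.

Let $|\cdot|$ be a non-archimedean absolute value on $\CC(S)$ which is trivial
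on $\CC$, and put $M = \max(1, |\overline{y}_1|,\dots,|\overline{y}_l|)$. For
$\rho > 0$, put $\| f \|_\rho = \sup_j |f_j| \rho^j$. This is ultrametric and
submultiplicative. For vectors we take the maximum over the entries. Since
$\partial$ raises degrees by at most $c$,
$$
\| f \|_\rho \leq M^{\deg f} \quad \mbox{if } \rho \leq M^{-c}. \eqno(5.2)
$$

{\bf Lemma 5.3.}
{\it If $\rho_k = M^{-2c(k+1)}$, then
$\| w^{(k)} \|_{\rho_k} = |\overline{w}^{(k)}|$.}
\vspace{2ex}

{\it Proof.}
For a vector $w$ and $A \geq 1$, the inequality
$\| w \|_\rho \leq A |\overline{w}|$ implies
$\| w \|_{\rho/A} = |\overline{w}|$. Indeed, every term of positive order is
divided by at least $A$. For $k = 0$, we apply this with $\rho = M^{-c}$ and
$A = M^c$, using (5.2) and $|\overline{w}^{(0)}| \geq 1$.

Assume the assertion for $k$. By (5.1),
$|\overline{w}^{(k)}|^4 \leq M^c |\overline{w}^{(k+1)}|$. With (5.2) this gives
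$$
\| w^{(k+1)} \|_{\rho_k} \leq M^c |\overline{w}^{(k)}|^4
\leq M^{2c} |\overline{w}^{(k+1)}|,
$$
and we take $A = M^{2c}$.
\ $\square$
\vspace{2ex}

5.3. \
{\it Proof of Theorem 5.1.}
Fix $t$. Let $R_{k,m} \subset R$ be the space of values at $(w^{(k)}; 1, y)$ of
forms of bidegree $(m,m)$ over $\CC$. Its dimension is the Hilbert function of
$Y_k$, so that for fixed $k$ and $m \to \infty$,
$$
\dim R_{k,m} = (1 + o(1)) \deg Y_k \cdot m^d / d! \, . \eqno(5.3)
$$
Put $b_k = 1 + 2c(k+1)t$. For $f \in R_{k,m}$, (5.2) and Lemma 5.3 give
$\| f \|_{\rho_k} \leq |\overline{w}^{(k)}|^m M^m$. Hence
$$
|f_j| \leq |\overline{w}^{(k)}|^m M^{b_k m} \qquad (0 \leq j < tm).
$$
Apply this to the absolute values $\exp(-{\rm ord}_\Gamma)$, where $\Gamma$
runs over the prime divisors of a resolution $\widetilde{S}_k$ of $S_k$. The
numbers $\log |\overline{w}^{(k)}|$ and $\log M$ are the coefficients of
$\Gamma$ in divisors representing the pullbacks of ${\mathcal O}(1,0)$ and
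${\mathcal O}(0,1)$. Thus for each $j < tm$, $f \mapsto f_j$ is a linear map
from $R_{k,m}$ to $H^0(\widetilde{S}_k, {\mathcal O}(m, b_k m))$. It follows
that ${\rm ord}_S f \geq tm$ imposes at most
$$
tm \cdot h^0 \left( \widetilde{S}_k, {\mathcal O}(b_k m, b_k m) \right)
= (1 + o(1)) \, t \, b_k^{d-1} \deg S_k \cdot m^d / (d-1)! \eqno(5.4)
$$
linear conditions. As $b_k$ is linear in $k$, Lemma 5.2 allows us to choose $k$
with
$$
\deg Y_k > d \, t \, b_k^{d-1} \deg S_k .
$$
By (5.3) and (5.4), for large $m$ there is a nonzero $f \in R_{k,m}$ with
${\rm ord}_S f \geq tm$.

Let $E$ be the sum of the polar divisors of the $y_i$ on $U$; it does not
contain $S$. Then $f$ is the local expression of a section of
$\phi_{2^k}^* {\mathcal O}(m) \otimes {\mathcal O}(mE)$ on $U$. By (3.1), the
class
$$
4^{k+1} \theta + H + E - tS
$$
is effective on $U$. We push it forward by the proper morphism
$q : U \to \Mc_{g,1}$. We have $q_* S = d_1 \delta_1$ with $d_1 > 0$, and the
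assertion holds with $L_0 = q_*(H+E)/d_1$.
\ $\square$

\head{6. Non-polyhedrality}

6.1. \
Let ${\mathcal C} \subset V$ be the closure of the cone spanned by the
effective divisors of $\Mc_{g,1}$. It contains $\theta$, as one sees by pushing
forward (3.1) and letting $N \to \infty$.
\vspace{2ex}

{\bf Proposition 6.1.}
{\it For every $a \in \RR$, we have
$a \theta - \delta_1 \notin {\mathcal C}$.}
\vspace{2ex}

{\it Proof.}
Assume that $a \theta - \delta_1$ is the limit of the classes of effective
$\RR$-divisors $t_i \Delta_1 + Z_i$, where $\Delta_1$ is not a component of
$Z_i$. We have $Q(Z_i, \kappa) \geq 0$ by Proposition 3.3 (1), and
$Q(\delta_1, \kappa) > 0$ by Proposition 4.5. So the $t_i$ are bounded. After
passing to a subsequence, the classes of the $Z_i$ converge to
$$
L = a \theta - \tau \delta_1, \qquad \tau \geq 1 .
$$
Let $D \neq \Delta_1$ be a prime divisor, and let $m_i$ be its coefficient in
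$Z_i$. By Theorem 4.4,
$$
0 \leq m_i Q(\theta, D) \leq Q(\theta, Z_i) \longrightarrow Q(\theta, L) = 0
$$
and $Q(\theta, D) > 0$. Hence $m_i \to 0$. Two distinct prime divisors meet in
an effective cycle, so Proposition 3.3 (1) gives $Q(D, Z_i) \geq m_i Q(D,D)$.
In the limit, $Q(D, L) \geq 0$.

This holds for every component $D$ of every $Z_i$. Hence $Q(Z_i, L) \geq 0$,
and so $Q(L,L) \geq 0$. But Theorem 4.4 and Proposition 4.5 give
$Q(L,L) = \tau^2 Q(\delta_1, \delta_1) < 0$.
\ $\square$
\vspace{2ex}

6.2. \
We can now prove the main result.
\vspace{2ex}

{\bf Theorem 6.2.}
{\it If $g \geq 3$, then neither ${\mathcal C}$ nor
$\Eff \left( \Mb_{g,1} \right)$ is polyhedral.}
\vspace{2ex}

{\it Proof.}
By Theorem 5.1, the cone ${\mathcal C} + \RR \theta$ contains
$L_0/t - \delta_1$ for every positive integer $t$. By Proposition 6.1, it does
not contain the limit $-\delta_1$. So ${\mathcal C} + \RR \theta$ is not
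closed. Since a cone spanned by finitely many rays is closed, ${\mathcal C}$ is
not polyhedral.

The image of $\Eff(\Mb_{g,1})$ under restriction to $\Mc_{g,1}$ is contained in
${\mathcal C}$ and contains all effective classes. If $\Eff(\Mb_{g,1})$ were
polyhedral, this image would be polyhedral, hence closed, hence equal to
${\mathcal C}$. This is a contradiction.
\ $\square$
\vspace{2ex}

{\bf Corollary 6.3.}
{\it Let $g, n \geq 1$. Then $\Eff \left( \Mb_{g,n} \right)$ is polyhedral if
and only if $(g,n)$ is $(1,1)$, $(1,2)$ or $(2,1)$.}
\vspace{2ex}

{\it Proof.}
The first two spaces have Picard number $\leq 2$. The cone of $\Mb_{2,1}$ is
spanned by the Weierstrass divisor and the two boundary divisors [R]. The
remaining cases are covered by [CC] for $g = 1$, $n \geq 3$, by [M2] for
$g, n \geq 2$, and by Theorem 6.2 for $g \geq 3$, $n = 1$.
\ $\square$

\head{References}

\begin{itemize}

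\item[{[ACZ]}]
Y. Andr\'e, P. Corvaja and U. Zannier,
The Betti map associated to a section of an abelian scheme
(with an appendix by Z. Gao),
Invent. Math. {\bf 222} (2020) 161--202.

\item[{[ACG]}]
E. Arbarello, M. Cornalba and P. A. Griffiths,
Geometry of algebraic curves, Vol. II, Springer, 2011.

\item[{[ACGH]}]
E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris,
Geometry of algebraic curves, Vol. I, Springer, 1985.

\item[{[BT]}]
E. Bedford and B. A. Taylor,
The Dirichlet problem for a complex Monge--Amp\`ere equation,
Invent. Math. {\bf 37} (1976) 1--44.

\item[{[CLTU]}]
A.-M. Castravet, A. Laface, J. Tevelev and L. Ugaglia,
Blown-up toric surfaces with non-polyhedral effective cone,
J. Reine Angew. Math. {\bf 800} (2023) 1--44.

\item[{[CKS]}]
E. Cattani, A. Kaplan and W. Schmid,
Degeneration of Hodge structures,
Ann. of Math. {\bf 123} (1986) 457--535.

\item[{[CC]}]
D. Chen and I. Coskun,
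Extremal effective divisors on $\Mb_{1,n}$,
Math. Ann. {\bf 359} (2014) 891--908.

\item[{[CGT]}]
C. Ciliberto, G. van der Geer and M. Teixidor i Bigas,
On the number of parameters of curves whose Jacobians possess nontrivial
endomorphisms,
J. Algebraic Geom. {\bf 1} (1992) 215--229.

\item[{[DM]}]
C. Deninger and J. Murre,
Motivic decomposition of abelian schemes and the Fourier transform,
J. Reine Angew. Math. {\bf 422} (1991) 201--219.

\item[{[DGH]}]
V. Dimitrov, Z. Gao and P. Habegger,
Uniformity in Mordell--Lang for curves,
Ann. of Math. {\bf 194} (2021) 237--298.

\item[{[FP]}]
C. Faber and R. Pandharipande,
Hodge integrals, partition matrices, and the $\lambda_g$ conjecture,
Ann. of Math. {\bf 157} (2003) 97--124.

\item[{[F]}]
W. Fulton,
Intersection theory, second edition, Springer, 1998.

\item[{[G]}]
P. A. Griffiths,
Periods of integrals on algebraic manifolds, III,
Publ. Math. IHES {\bf 38} (1970) 125--180.

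\item[{[H]}]
R. Hain,
Normal functions and the geometry of moduli spaces of curves,
in: Handbook of moduli, Vol. I, International Press, 2013, pp. 527--578.

\item[{[K]}]
S. Keel,
Basepoint freeness for nef and big line bundles in positive characteristic,
Ann. of Math. {\bf 149} (1999) 253--286.

\item[{[Koi]}]
S. Koizumi,
Theta relations and projective normality of abelian varieties,
Amer. J. Math. {\bf 98} (1976) 865--889.

\item[{[Ko]}]
J. Koll\'ar,
Subadditivity of the Kodaira dimension: fibers of general type,
in: Algebraic geometry, Sendai, 1985,
Adv. Stud. Pure Math., Vol. 10, North-Holland, 1987, pp. 361--398.

\item[{[Mo]}]
N. Mok,
Aspects of K\"ahler geometry on arithmetic varieties,
in: Several complex variables and complex geometry,
Proc. Sympos. Pure Math., Vol. 52, Part 2, Amer. Math. Soc., 1991,
pp. 335--396.

\item[{[M1]}]
S. Mullane,
On the effective cone of $\Mb_{g,n}$,
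Adv. Math. {\bf 320} (2017) 500--519.

\item[{[M2]}]
S. Mullane,
Non-polyhedral effective cones from the moduli space of curves,
Trans. Amer. Math. Soc. {\bf 374} (2021), arXiv:2001.08204.

\item[{[P]}]
R. Pandharipande,
Descendent bounds for effective divisors on $\Mb_g$,
J. Algebraic Geom. {\bf 21} (2012) 299--303.

\item[{[R]}]
W. F. Rulla,
The birational geometry of $\overline{M}_3$ and $\overline{M}_{2,1}$,
Ph.D. thesis, University of Texas at Austin, 2001.

\end{itemize}

\end{document}
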